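\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\GG{\mathbb G}\def\bA{\mathbb A}
\def\sB{\mathsf B}\def\sO{\mathsf O}\def\PL{\mathsf{PL}}\def\Top{\mathsf{Top}}
\def\Diff{\mathsf{Diff}}\def\Lift{\mathsf{Lift}}\def\Aut{\mathsf{Aut}}\def\Homeo{\mathsf{Homeo}}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\bF{\mathbf F}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\BGbar}{\ov{\sB\Gamma}}

\begin{document}

\title{Piecewise linear foliations\\ and nonabelian Poincar\'e duality}
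\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every vector bundle is the normal bundle of a piecewise linear Haefliger structure. Thus Bott's obstruction to integrability has no piecewise linear counterpart, in any codimension, and every smooth bundle of closed manifolds is cobordant to a flat piecewise linear bundle. We also prove the piecewise linear Haefliger--Thurston conjecture in codimension three: the classifying space for framed structures is $6$-connected. In codimension two it is $5$-connected, one degree more than conjectured. The proofs regard a piecewise linear germ as a cone and apply nonabelian Poincar\'e duality to its link.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this work, we study piecewise linear (PL) foliations by methods resembling those used for manifolds with singularities. Near any point, a PL homeomorphism is a cone. A local question in dimension $n$ can therefore be traded for a global question about the link, which is a sphere of dimension $n-1$. Nonabelian Poincar\'e duality trades this in turn for a local question in dimension $n-1$. We use the resulting induction both to construct foliations and to compute the low-dimensional homotopy of their classifying space.

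Our motivation is the question of which bundles occur as normal bundles of foliations. A \emph{Haefliger structure} of codimension $n$ is an $\RR^n$-microbundle, called its normal bundle, together with a germ along the zero section of a foliation transverse to the fibers~\cite{Hae}. Which normal bundles occur depends on the regularity. In class $C^2$, Bott proved that the rational Pontryagin ring of the normal bundle vanishes above degree $2n$~\cite{Bo}. In classes $C^0$ and $C^1$ there is no obstruction, by work of Mather, Thurston, and Tsuboi~\cite{Ma,Th,Ts}. In those two classes the group of compactly supported automorphisms of $\RR^n$ has the same homology in its discrete and in its usual topology.

The PL case, whose study goes back to Haefliger and to Gelfand--Fuks~\cite{GF}, is covered by neither argument. Write $\Gamma_n$ for the \'etale groupoid of germs of PL homeomorphisms of $\RR^n$. Its classifying space classifies PL Haefliger structures up to concordance, and the normal bundle gives a fiber sequence
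\[
\BGbar_n\longrightarrow \sB\Gamma_n\xrightarrow{\ \nu\ }\sB\PL(n)~.
\]
There is no Bott connection here. Neither is the fiber contractible: Greenberg showed that $\BGbar_1$ is the join $\sB\RR^\delta\ast\sB\RR^\delta$~\cite{Gr1}. Nevertheless, all vector bundles occur.

\begin{theorem}\label{existence}
For every $n\geq1$, the map $\sB\sO(n)\to\sB\PL(n)$ lifts along $\nu$ to a map
\[
\sB\sO(n)\longrightarrow\sB\Gamma_n~.
\]
In particular, every vector bundle over a polyhedron, of any dimension, is the normal bundle of a PL Haefliger structure.
\end{theorem}

\begin{cor}\label{bott}
The map $\QQ[p_1,\dots,p_{\lfloor n/2\rfloor}]\to H^*(\sB\Gamma_n;\QQ)$ given by the Pontryagin classes of the normal bundle is injective.
\end{cor}

The closest earlier results concern codimension two. There the failure of Bott's vanishing can be seen from the theorem of Ghys and Sergiescu that all powers of the Euler class are nonzero for PL actions on the circle~\cite{GS}; see also~\cite{N2}. Theorem~\ref{existence} has the following consequence for groups of homeomorphisms.

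\begin{cor}\label{flat}
For a closed smooth manifold $M$, the homomorphism $H_*(\sB\Diff(M))\to H_*(\sB\PL(M))$ factors through the homology of the discrete group $\PL(M)^\delta$. Every smooth $M$-bundle over a closed oriented manifold is cobordant, as a PL $M$-bundle, to a flat one.
\end{cor}

Next one can ask to what extent a Haefliger structure is determined by its normal bundle. The PL version of the Haefliger--Thurston conjecture asserts that $\BGbar_n$ is $2n$-connected; see~\cite{N2} and~\cite[\S9]{NY}. It holds for $n=1$ by Greenberg's calculation. Nariman proved it for $n=2$~\cite{N2}, using a model of Greenberg~\cite{Gr2} and Suslin's work on the $K$-theory of $\RR$. For $n\geq3$ we know of no published bound beyond $n$-connectedness. Our second theorem settles codimension three.

\begin{theorem}\label{connectivity}
The space $\BGbar_3$ is $6$-connected. The space $\BGbar_2$ is $5$-connected.
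\end{theorem}

So on a polyhedron of dimension at most six, concordance classes of PL Haefliger structures of codimension three correspond bijectively to isomorphism classes of vector bundles of rank three. The two theorems together give the following.

\begin{cor}\label{groups}
Let $M$ be a closed PL manifold of dimension two or three. The homomorphism
\[
H_i(\PL(M)^\delta)\longrightarrow H_i(\sB\PL(M))
\]
is a split surjection for all $i$, and an isomorphism for $i\leq3$.
\end{cor}

We do not address the Haefliger--Thurston conjecture for $n\geq4$. The proof of Theorem~\ref{connectivity} uses the equivalence $\sO(n)\simeq\PL(n)$, which for $n=3$ is Hatcher's theorem~\cite{Hat}.

Our view of germs as cones follows the work of Ayala, Francis, and Tanaka on singular manifolds~\cite{AFT}. They build singularities by induction on depth from cones $\RR^{n-k}\times C(X)$, reduce the symmetries of a cone to those of its link, and pass from local to global by collar-gluings. Their nonabelian Poincar\'e duality identifies the resulting global invariants with spaces of sections. Our argument has analogous steps, with discrete groups of symmetries. In this setting the duality is a theorem of Mather--Thurston type, a connection made explicit in~\cite{N1}. For Theorem~\ref{existence} we use Nariman's PL version of that theorem. For Theorem~\ref{connectivity} we prove a version for homogeneous PL homeomorphisms, by the homology fibration method of Segal and McDuff~\cite{Se,Mc}. The idea of modeling $\sB\Gamma_n$ inductively on homogeneous germs is Greenberg's~\cite{Gr2}. The gain in connectivity comes from a cancellation: once the symmetries of the link are replaced by a space of sections, ordinary Poincar\'e duality on the link removes all linear terms from this model.

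The paper is arranged as follows. Section 2 filters the nerve of $\Gamma_n$ by depth and obtains a collar-gluing description of its homology. Section 3 states the two duality theorems and proves the cancellation lemma. Section 4 proves Theorem~\ref{existence}, and Section 5 proves Theorem~\ref{connectivity}. Section 6 contains the deferred proof of the homogeneous duality theorem. A reader who wants only Theorem~\ref{existence} needs just \S\ref{pl-duality} and Section 4.

\subsection{Conventions}
Homology has integer coefficients unless stated otherwise. Fibers, pushouts, and limits of spaces are homotopy fibers, pushouts, and limits. The classifying space of an \'etale groupoid is the homotopy colimit of its nerve $N_\bullet$; the spaces $N_q$ are manifolds which need not be Hausdorff. We write $\PL(M)$ for the simplicial group of PL homeomorphisms and $\PL(M)^\delta$ for its group of vertices. The spaces $\sB\PL(n)$ and $\sB\Top(n)$ classify PL and topological microbundles. For elementary PL topology we refer to~\cite{RS}.

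We use two standard facts. First, $\BGbar_n$ is $(n-1)$-connected, by Haefliger's argument~\cite{Hae,N1}; we need only that it is simply connected for $n\geq2$. Second, for $n\leq3$ the maps from $\sO(n)$ to $\PL(n)$, to $\Top(n)$, and to $\Homeo(S^{n-1})$ are equivalences; see~\cite{Hat} for the deepest case.

\section{Piecewise linear germs as cones}

In this section we replace $\Gamma_n$ by a groupoid of homogeneous germs, and decompose the classifying space of the latter along the link of the origin. A model of this kind is due to Greenberg~\cite{Gr2}. We give proofs in the form we need. Throughout, $n\geq2$ and $m=n-1$.

\subsection{Depth}
Let $\delta_{x,t}$ be the dilation of $\RR^n$ with center $x$ and ratio $t>0$.

\begin{definition}
A point $x$ is a \emph{cone point} of a PL homeomorphism $F$ of $\RR^n$ if $F\delta_{x,t}=\delta_{F(x),t}F$ for all $t>0$. Write $E(F)$ for the set of cone points.
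\end{definition}

Each germ at $x$ of a PL homeomorphism extends uniquely to a PL homeomorphism of $\RR^n$ with cone point $x$. We call this its \emph{conical extension}. The composite $\delta_{x,t}\delta_{y,1/t}$ is translation by $(1-t)(x-y)$. Hence, for $x,y\in E(F)$,
\begin{equation}\label{translate}
F\bigl(z+s(x-y)\bigr)=F(z)+s\bigl(F(x)-F(y)\bigr)\qquad (z\in\RR^n,\ s\in\RR)~.
\end{equation}
So $E(F)$ is an affine subspace if it is nonempty, and $F$ is affine on it. The same calculation, made near an arbitrary point $y$, shows that the conical extension of the germ of $F$ at $y$ has all points of $E(F)\cup\{y\}$ as cone points.

A point of $N_q\Gamma_n$ is a string of composable germs $f_1,\dots,f_q$ starting at some $x$. Let $\bF=(F_1,\dots,F_q)$, where $F_i$ is the conical extension of $f_i\cdots f_1$, and put $E(\bF)=\bigcap_iE(F_i)$. This identifies the points of $N_q\Gamma_n$ with the pairs $(\bF,x)$ for which $x\in E(\bF)$. The \emph{depth} of $\bF$, or of such a point, is the codimension of $E(\bF)$. Simplicial operators do not increase depth.

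Taking germs of $\bF$ gives an open embedding $\RR^n\to N_q\Gamma_n$, which we call the \emph{sheet} of $\bF$. By the observation above, the points of the sheet outside $E(\bF)$ have depth strictly less than that of $\bF$.

\subsection{Homogeneous germs}
A map $F$ is \emph{homogeneous} if $F(tx)=tF(x)$ for $t>0$.

\begin{definition}
Let $G_n$ be the discrete group of homogeneous PL homeomorphisms of $\RR^n$. Let $\Gamma^0_n\subset\Gamma_n$ be the open subgroupoid of germs of elements of $G_n$, at all points of $\RR^n$. Let $\Gamma_n^*$ be its restriction to $\RR^n\sm0$.
\end{definition}

A PL germ belongs to $\Gamma_n^0$ exactly when all of its affine pieces are linear, and this holds exactly when its conical extension belongs to $G_n$.

\begin{prop}\label{homogeneous}
The map $\sB\Gamma_n^0\to\sB\Gamma_n$ induces a homology isomorphism on fibers over $\sB\PL(n)$.
\end{prop}

\begin{proof}
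Passing to orientation double covers does not change these fibers. So in this proof all germs and homeomorphisms preserve orientation. The base is now simply connected. By the relative Serre spectral sequence, it is enough to prove that the map of total spaces is a homology isomorphism.

Let $N_q^{\leq k}\subset N_q\Gamma_n$ be the open set of points of depth at most $k$. It is covered by $N_q^{\leq k-1}$ and the sheets of the tuples of depth $k$. Two distinct such sheets meet only inside $N_q^{\leq k-1}$. Using singular simplices subordinate to this cover, we find that $H_*(N_q^{\leq k},N_q^{\leq k-1})$ is concentrated in degree $k$, where it equals
\[
C^k_q=\bigoplus_{\bF\text{ of depth }k}o\bigl(E(\bF)\bigr)~,\qquad o(E):=H_k(\RR^n,\RR^n\sm E)\cong\ZZ~.
\]
For $\Gamma_n^0$ we obtain the subcomplex of $C^k_\bullet$ indexed by tuples in $G_n$. The filtration is finite, so it suffices to prove that the inclusion of this subcomplex is a quasi-isomorphism.

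For a subset $J=\{j_1>\dots>j_r\}$ of $\{0,\dots,k-1\}$, define a discrete groupoid $\cG_J$. Its objects are flags $E\subset E_1\subset\dots\subset E_r$ of affine subspaces of codimensions $k,j_1,\dots,j_r$. Its morphisms are the PL homeomorphisms which carry one flag to another and have every point of the largest member as a cone point. A $q$-simplex of its nerve is thus a tuple $\bF$ with a flag inside $E(\bF)$. Forgetting the subspaces $E_i$, with alternating signs, makes
\[
\bigoplus_J C_*\bigl(\cG_J;o(E)\bigr)
\]
a double complex. Fix $\bF$ and $E$. The corresponding complex in the $J$-direction is the augmented chain complex of the poset of affine subspaces $E'$ with $E\subsetneq E'\subset E(\bF)$. This poset has a greatest element unless $E=E(\bF)$, in which case it is empty. Hence the total complex projects quasi-isomorphically onto $C^k_\bullet$. The same holds for $\Gamma_n^0$, with the subgroupoids $\cG_J^0$ of linear flags and homogeneous maps.

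It remains to compare $\cG_J^0$ with $\cG_J$. Both are connected. Let $A^0\subset A$ be the two automorphism groups of a linear flag. By~\eqref{translate}, the translations along $E$ form a normal subgroup of $A$, and $A=E\rtimes A^0$. The Hochschild--Serre spectral sequence has terms
\[
H_p\bigl(A^0;H_q(E^\delta)\otimes o(E)\bigr)~.
\]
For $q>0$ the coefficient module is the rational vector space $\Lambda^q_\QQ E\otimes o(E)$. The central element $\delta_{0,2}\in A^0$ acts on it by $2^q$, and acts trivially on group homology. So these terms vanish, and $H_*(A^0;o(E))\to H_*(A;o(E))$ is an isomorphism.
\end{proof}

\subsection{A collar-gluing}
Write $X=\sB\Gamma_n^*$, and let $S\cong S^m$ be the sphere of rays in $\RR^n$.

\begin{lemma}\label{gluing}
Taking germs gives a pushout square
\[
\xymatrix{
(\RR^n\sm0)_{hG_n}\ar[r]\ar[d]&X\ar[d]\\
(\RR^n)_{hG_n}\simeq\sB G_n\ar[r]&\sB\Gamma_n^0~.}
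\]
\end{lemma}

\begin{proof}
The space $N_q\Gamma_n^0$ is the union of the open set $N_q\Gamma_n^*$ and one sheet for each $\bF\in G_n^q$. Each sheet meets the union of $N_q\Gamma_n^*$ and the other sheets in exactly $\RR^n\sm0$. A union of two open sets is a homotopy pushout. Adding the sheets one at a time and passing to the filtered union gives the assertion in simplicial degree $q$. Now realize.
\end{proof}

A $\Gamma_n^*$-structure is given by local maps to $\RR^n\sm0$ with homogeneous transition maps. Projecting to $S$ gives it a \emph{reduced normal microbundle} of dimension $m$. Its full normal microbundle comes from a principal $\RR_{>0}$-bundle over the reduced one, trivialized along the zero section, and this is a contractible choice. We obtain a fiber sequence
\[
Y\longrightarrow X\longrightarrow\sB\Top(m)~,
\]
which defines $Y$.

Let $\GG_n=C(S,\RR_{>0})\rtimes\Homeo(S)$ be the topological group of all homogeneous homeomorphisms of $\RR^n$. There is a commutative diagram
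\begin{equation}\label{rows}
\vcenter{\xymatrix{
\sB G_n\ar[d]&S_{hG_n}\ar[l]\ar[r]\ar[d]&X\ar[d]\\
\sB\GG_n&S_{h\GG_n}\ar[l]\ar[r]^-{\simeq}&\sB\Top(m)~.}}
\end{equation}
The lower right map classifies the vertical tangent microbundle. It is an equivalence because the stabilizer of a point in $\Homeo(S)$ is $\Homeo(\RR^m)$. Taking pushouts of the rows gives a map
\[
\mu\colon\sB\Gamma_n^0\longrightarrow\sB\GG_n~.
\]
The spaces in the lower row carry compatible $n$-dimensional microbundles, which pull back to the normal microbundles in the upper row. So $\mu$ is a map over $\sB\Top(n)$.

Let $\ov{\sB G}_n$ be the fiber of $\sB G_n\to\sB\GG_n$. Let $\ov X\to S$ be the pullback of $X$ along the tangent classifier $S\to\sB\Top(m)$. Its fiber is $Y$.

\begin{cor}\label{model}
For $n=2,3$, the space $\BGbar_n$ has the homology of the pushout of
\begin{equation}\label{span}
\ov{\sB G}_n\longleftarrow\ov{\sB G}_n\times S\longrightarrow\ov X~.
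\end{equation}
Here the left map is the projection and the right map is a map over $S$.
\end{cor}

\begin{proof}
The diagram~\eqref{span} is the fiber over $\sB\GG_n$ of the upper row of~\eqref{rows}. Its pushout is therefore the fiber of $\mu$. Since $\sB\GG_n\to\sB\Top(n)\leftarrow\sB\PL(n)$ are equivalences for $n\leq3$, Proposition~\ref{homogeneous} finishes the proof.
\end{proof}

\section{Nonabelian Poincar\'e duality on the link}

In this section we describe the homology of a discrete group of symmetries of the link by a space of sections. We then determine the effect of this description on the pushout~\eqref{span}.

\subsection{Piecewise linear symmetries}\label{pl-duality}
Let $M$ be a closed PL manifold of dimension $d\geq1$. Let $\cM(M)$ be the classifying space for PL $M$-bundles equipped with a lift of the vertical tangent microbundle along $\nu\colon\sB\Gamma_d\to\sB\PL(d)$. The fiber of $\cM(M)\to\sB\PL(M)$ is the space of sections of a fibration over $M$ with fiber $\BGbar_d$. The horizontal foliation of a flat bundle supplies such a lift. We use the following PL Mather--Thurston theorem.

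\begin{theorem}[Nariman~\cite{N1}]\label{nariman}
The map $\sB\PL(M)^\delta\to\cM(M)$ induces a homology isomorphism on fibers over $\sB\PL(M)$.
\end{theorem}

\subsection{Homogeneous symmetries}
Theorem~\ref{nariman} does not apply to $G_n$, whose action on $S$ is piecewise projective and is not faithful. For an $m$-manifold $U$, let $\Lift(U)$ be the space of lifts of its tangent classifier along $X\to\sB\Top(m)$. Thus $\Lift(S)$ is the space of sections of $\ov X\to S$. The next theorem is proved in Section~\ref{technical}.

\begin{theorem}\label{duality}
For $n=2,3$, the map $\ov{\sB G}_n\to\Lift(S)$ adjoint to the right map of~\eqref{span} is a homology isomorphism.
\end{theorem}

\subsection{Cancellation}

\begin{lemma}\label{cancel}
Let $m,c\geq1$. Let $Z\to S^m$ be a fibration with $(m+c-1)$-connected fibers, and let $\cL$ be its space of sections. The pushout $W$ of
\[
\cL\longleftarrow\cL\times S^m\xrightarrow{\ \mathsf{ev}\ }Z
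\]
satisfies $\widetilde H_i(W)=0$ for $i\leq m+2c$.
\end{lemma}

\begin{proof}
Write $W=Z\cup(\cL\times D^{m+1})$. The sequence of the pair $(W,Z)$ reads
\[
H_{i-m}(\cL)\xrightarrow{e}\widetilde H_i(Z)\to\wid\!\!\phantom{}\,\widetilde H_i(W)\to H_{i-m-1}(\cL)\xrightarrow{e}\widetilde H_{i-1}(Z)~,
\]
where $e(a)=\pm\mathsf{ev}_*(a\times[S^m])$. So we must show that $e$ is bijective on $H_j(\cL)$ for $j<2c$ and surjective for $j=2c$.

The fibers $Z_x$ are $m$-connected, so there is a section. Choose one and use it for base points. The spectrum $P=\lim_{x\in S^m}\Sigma^\infty Z_x$ is $(c-1)$-connected. By the Freudenthal theorem, $Z_x\to\Omega^\infty\Sigma^\infty Z_x$ is $(2m+2c-1)$-connected. Hence $\cL\to\Omega^\infty P$ is $(m+2c-1)$-connected. By the same theorem, the counit $\Sigma^\infty\Omega^\infty P\to P$ is $2c$-connected. Since $m\geq1$, the canonical map $\Sigma^\infty\cL\to P$ is $2c$-connected.

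Smashing with $H\ZZ$ commutes with the finite limit defining $P$. Let $\cC$ be the local system of chain complexes $x\mapsto\widetilde C_*(Z_x)$. We obtain a $2c$-connected map
\[
\widetilde C_*(\cL)\longrightarrow C^*(S^m;\cC)\xrightarrow[\ \simeq\ ]{\cap[S^m]}C_{*+m}(S^m;\cC)\simeq C_{*+m}(Z,S^m)~.
\]
Evaluation is a map to $\cC$ from the constant system $\widetilde C_*(\cL)$. Naturality of the cap product for this map identifies the composite above with $e$ on reduced homology. Finally, $e$ takes the remaining summand $H_0(\cL)$ isomorphically onto the remaining summand $\widetilde H_*(S^m)$ of $\widetilde H_*(Z)$.
\end{proof}

\section{Existence of Haefliger structures}

In this section we prove Theorem~\ref{existence}. We use fiberwise Whitehead triangulation. It gives maps $\sB\Diff(M)\to\sB\PL(M)$, compatibly with vertical tangent bundles and with the maps $\sB\sO(d)\to\sB\PL(d)$~\cite{BL}.

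\subsection{Coning}
Let $Q$ be the boundary of the cube $[-1,1]^n$. A PL homeomorphism of $Q$ extends homogeneously to an element of $G_n$. Taking germs at the origin gives the upper map in a commutative square
\begin{equation}\label{cone}
\vcenter{\xymatrix{
\sB\PL(Q)^\delta\ar[r]\ar[d]&\sB\Gamma_n\ar[d]^\nu\\
\sB\PL(Q)\ar[r]&\sB\PL(n)~,}}
\end{equation}
whose lower map sends a sphere bundle to its fiberwise open cone.

\begin{lemma}\label{extend}
For $n\geq2$, the upper map of~\eqref{cone} extends to a map $\cM(Q)\to\sB\Gamma_n$ over the lower map.
\end{lemma}

\begin{proof}
Write $A=\sB\PL(Q)^\delta$ and $B=\sB\PL(Q)$, and let $Z\to B$ be the pullback of $\nu$. Restriction of maps over $B$ is the map
\[
\lim_{b\in B}\mathsf{Map}\bigl(\cM(Q)_b,Z_b\bigr)\longrightarrow\lim_{b\in B}\mathsf{Map}(A_b,Z_b)~.
\]
Each $Z_b\simeq\BGbar_n$ is simply connected, and so is local with respect to integral homology. Each $A_b\to\cM(Q)_b$ is a homology isomorphism by Theorem~\ref{nariman}. Thus restriction is a limit of equivalences, hence an equivalence.
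\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{existence}]
For $n=1$, the group $\sO(1)$ is discrete and acts linearly on $\RR$, which gives the lift.

Let $n\geq2$, and suppose a lift $s\colon\sB\sO(n-1)\to\sB\Gamma_{n-1}$ is given. Consider the unit sphere bundle of the universal vector bundle over $\sB\sO(n)$. Its vertical tangent microbundle underlies a vector bundle of rank $n-1$, so $s$ lifts it to $\sB\Gamma_{n-1}$. The triangulated sphere bundle together with this lift is classified by a map $\sB\sO(n)\to\cM(Q)$. Lemma~\ref{extend} gives a composite
\[
\sB\sO(n)\longrightarrow\cM(Q)\longrightarrow\sB\Gamma_n~.
\]
Its normal microbundle is the fiberwise open cone on the sphere bundle. This is the PL microbundle underlying the universal vector bundle, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bott}]
Pull back along the lift. The classes $p_1,\dots,p_{\lfloor n/2\rfloor}$ are algebraically independent in $H^*(\sB\sO(n);\QQ)$.
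\end{proof}

\begin{proof}[Proof of Corollary~\ref{flat}]
Apply Theorem~\ref{existence} to the vertical tangent bundle of the universal smooth $M$-bundle. This lifts $\sB\Diff(M)\to\sB\PL(M)$ to $\cM(M)$. By Theorem~\ref{nariman} and the Serre spectral sequence, $\sB\PL(M)^\delta\to\cM(M)$ is an isomorphism on homology. It is therefore also an isomorphism on oriented bordism. Both statements follow.
\end{proof}

\begin{remark}
In the smooth category this induction fails at the square~\eqref{cone}, because the cone on a diffeomorphism is usually not smooth. Such cones are among the morphisms of singular manifolds in~\cite{AFT}. In the PL category they are already ordinary automorphisms of $\RR^n$.
\end{remark}

\section{The Haefliger--Thurston conjecture}

In this section $n$ is two or three. By Lemma~\ref{cancel}, we need only a modest bound on the connectivity of $Y$. It comes from the abelianization of the group $G_n^+$ of orientation-preserving elements of $G_n$.

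\subsection{Perfectness}
Let $\Sigma$ be a complete simplicial fan in $\RR^n$, let $r$ be one of its rays, and let $\lambda>0$. Define $D_{\Sigma,r}(\lambda)\in G_n^+$ to be linear on each cone of $\Sigma$, to multiply $r$ by $\lambda$, and to fix the other rays pointwise.

\begin{lemma}\label{perfect}
The group $G_n^+$ is perfect. It is generated by elements each of which is the identity on some nonempty open set.
\end{lemma}

\begin{proof}
Let $g\in G_n^+$, and let $|\cdot|$ be the maximum norm, whose unit sphere is $Q$. Choose $\Sigma$ so that $g(x)$, $|x|$, and $|g(x)|$ are linear on each of its cones. Let $D$ be the product of the maps $D_{\Sigma,r}(|g(v_r)|/|v_r|)$, where $v_r$ spans $r$. The functions $|gD^{-1}(x)|$ and $|x|$ are linear on each cone and agree on each ray, so they are equal. Hence $gD^{-1}$ is the cone on an element of $\PL^+(Q)^\delta$. So $G_n^+$ is generated by $\PL^+(Q)^\delta$ and the maps $D_{\Sigma,r}(\lambda)$.

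Each $D_{\Sigma,r}(\lambda)$ is the identity outside the star of $r$. By the PL disc theorem, each element of $\PL^+(Q)^\delta$ agrees on some small disc with an element supported in a ball. It is therefore a product of two elements which are each the identity on an open set. This proves the second statement.

The group $\PL^+(Q)^\delta$ is perfect, by Epstein~\cite{Ep} for the circle and by Nariman~\cite{N2} for the two-sphere. It remains to show that $D_{\Sigma,r}(\lambda)$ vanishes in $H_1(G_n^+)$.

We claim that its conjugacy class depends only on $\lambda$. The vectors $v_r$ span a simplicial sphere $P$. Let $L$ be the link of $v_r$ in $P$, and define $P'$ and $L'$ likewise for another pair $(\Sigma',r')$. Choose a PL homeomorphism $L\to L'$ and cone it to a map $v_r\ast L\to v_{r'}\ast L'$. The complements of the open stars are PL balls, so this extends to a PL homeomorphism $P\to P'$. It preserves orientation for a suitable choice on $L$. Its homogeneous extension $h\in G_n^+$ satisfies $h(av_r+z)=av_{r'}+h(z)$ for $a\geq0$ and $z$ in the cone on $L$. So $h$ conjugates $D_{\Sigma,r}(\lambda)$ to $D_{\Sigma',r'}(\lambda)$.

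Write $d(\lambda)\in H_1(G_n^+)$ for the common class. The product of $D_{\Sigma,r}(\lambda)$ over all rays of $\Sigma$ is the scalar $\lambda$. There are complete simplicial fans with $n+1$ rays and with $n+2$ rays. Therefore $(n+1)d(\lambda)=(n+2)d(\lambda)$, and $d(\lambda)=0$.
\end{proof}

\subsection{Connectivity}

\begin{prop}\label{Y}
The space $Y$ is $(m+1)$-connected.
\end{prop}

\begin{proof}
Since $\GG_n\simeq\sO(n)$, the space $\ov{\sB G}_n$ is connected, and there is an exact sequence
\[
\pi_1\mathsf{SO}(n)\longrightarrow\pi_1\ov{\sB G}_n\longrightarrow G_n^+\longrightarrow1~.
\]
The inclusion $\mathsf{SL}_n(\RR)\subset G_n$ shows that the first map factors through the universal cover of $\mathsf{SL}_n(\RR)$, which is a perfect group. By Lemma~\ref{perfect}, $H_1(\ov{\sB G}_n)=0$. By Theorem~\ref{duality}, the space $\Lift(S)$ is nonempty and connected, and its first homology vanishes.

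Suppose $m=1$. The tangent microbundle of $S$ is trivial, so $\Lift(S)$ is the free loop space of $Y$. Since this is connected, $Y$ is simply connected. Then $\pi_1\Lift(S)\cong\pi_2Y$. This group is abelian, and hence zero.

Suppose $m=2$. We first show that $Y$ is simply connected. The orientation double cover $X^+$ of $X$ is the classifying space of a groupoid with simply connected object space $\RR^3\sm0$. Its fundamental group is generated by the components of the space of arrows, subject to the relations given by composition. The germs of one element of $G_3^+$ form a connected set. So there is a surjection $G_3^+\to\pi_1X^+$, and it kills each element which is the identity on a nonempty open set. By Lemma~\ref{perfect}, $X^+$ is simply connected.

Homogenizing germs on the plane $\RR^2\times\{1\}$ defines a map $\sB\Gamma_2\to X$ over $\sB\Top(2)\simeq\sB\sO(2)$. By Theorem~\ref{existence}, the map $X\to\sB\Top(2)$ therefore has a section, and so is surjective on $\pi_2$. It follows that $Y$ is simply connected.

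Evaluation at a point gives a fiber sequence $\Omega^2Y\to\Lift(S)\to Y$. It gives first $\pi_2Y\cong\pi_0\Lift(S)=0$, and then $\pi_3Y\cong\pi_1\Lift(S)$. The last group is thus abelian, and hence zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connectivity}]
By Corollary~\ref{model} and Theorem~\ref{duality}, the space $\BGbar_n$ has the homology of the pushout of
\[
\Lift(S)\longleftarrow\Lift(S)\times S\xrightarrow{\ \mathsf{ev}\ }\ov X~.
\]
By Proposition~\ref{Y}, Lemma~\ref{cancel} applies with $c=2$. So the reduced homology of $\BGbar_n$ vanishes through degree $m+4=n+3$. Since $\BGbar_n$ is simply connected, it is $(n+3)$-connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
Let $n=\dim M$. Since $\sB\sO(n)\simeq\sB\PL(n)$, Theorem~\ref{existence} gives a section of $\nu$, and hence a section of $\cM(M)\to\sB\PL(M)$. The fiber of the latter map is a space of sections over an $n$-manifold with $(n+3)$-connected fibers, so it is $3$-connected. By Theorem~\ref{nariman}, $\cM(M)$ has the homology of $\PL(M)^\delta$.
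\end{proof}

\section{Topology of conical structures}\label{technical}

It remains to prove Theorem~\ref{duality}. We model $\ov{\sB G}_n$ by a space of geometric structures on $S$. We show that these satisfy an $h$-principle on open manifolds, and that they satisfy excision up to homology for the collar-gluing of two hemispheres. Throughout this section $m$ is one or two.

\subsection{Families}
Write $[v]\in S$ for the ray through $v\in\RR^n\sm0$.

\begin{definition}
Let $U$ be an $m$-manifold, let $T$ be a space, and let $W\subset T\times U$ be open. A \emph{chart} is a continuous map $\phi$ from an open subset of $W$ to $\RR^n\sm0$ for which $(t,x)\mapsto(t,[\phi(t,x)])$ is an open embedding into $T\times S$. A \emph{conical structure on $W$ over $T$} is a maximal atlas of charts, any two of which differ locally on $W$ by postcomposition with an element of $G_n$. Write $\cF(U)(T)$ for the set of conical structures on $T\times U$ over $T$. For $C\subset U$ compact, put $\cF(C)=\operatorname{colim}\cF(U')$, taken over the open neighborhoods $U'$ of $C$.
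\end{definition}

The level sets of the maps $[\phi]$ are called \emph{local leaves}. They project homeomorphically to open subsets of $T$. A chart extends to a map $\widetilde\phi_t(x,a)=a\,\phi(t,x)$ on an open subset of $U\times\RR_{>0}$. Conical structures can therefore be pulled back along families of \emph{homogeneous} embeddings, meaning $\RR_{>0}$-equivariant open embeddings of the spaces $U\times\RR_{>0}$. Isomorphisms of conical structures are understood in this sense, and supports are measured in $U$.

Let $\cD$ be the category of nonempty compact convex polyhedra and continuous maps. The \emph{realization} $|\cE|$ of a presheaf of sets on $\cD$ is its homotopy colimit. It is equivalent to the simplicial set $\cE(\Delta^\bullet)$, because each object of $\cD$ has contractible singular complex. Barycentric subdivision, and its chain homotopy to the identity, act naturally on the chains of this simplicial set. So a subpresheaf which contains each simplex of $\cE$ after sufficient subdivision has the same homology as $\cE$.

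Conical structures glue along finite covers of $T$ by subpolyhedra. Hence $\cF(U)(\Delta^\bullet)$ is a Kan complex, and its homotopy classes are represented by families over polyhedra.

\begin{lemma}\label{holonomy}
Let $\beta$ be a conical structure over $T$, defined near $\{t_0\}\times C$ with $C$ compact. Near $\{t_0\}\times C$ it is the pullback of the constant family $\beta_{t_0}$ along a family $k_t$ of homogeneous embeddings with $k_{t_0}=\mathrm{id}$. The germ of this family is unique.
\end{lemma}

\begin{proof}
In a chart we must take $k_t=\widetilde\phi_{t_0}^{-1}\widetilde\phi_t$. Transition maps are locally constant, so these formulas agree near $\{t_0\}\times C$. The resulting map $(t,z)\mapsto(t,k_tz)$ is a local homeomorphism which is the identity at $t_0$. By compactness it is injective over a smaller neighborhood of $\{t_0\}\times C$.
\end{proof}

We will combine this with the theorem of Edwards and Kirby~\cite[Theorem 5.1]{EK}. In the form we use, it says that an open embedding of a neighborhood of a compact set $C$, if close enough to the inclusion, agrees near $C$ with a compactly supported homeomorphism. This homeomorphism depends continuously on the embedding, and is the identity for the inclusion. The statement extends to homogeneous embeddings by cutting off the logarithm of the radial factor.

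\begin{lemma}\label{unique}
Let $D\subset S$ be a closed disc. For conical structures over a point, the following hold.
\begin{enumerate}
\item Every structure near $\partial D$ extends over $D$. Any two extensions are related by an isomorphism with compact support in $\mathring D$.
\item Every structure on $S$ is isomorphic to the standard one, whose automorphism group is $G_n$.
\item Let $O\subset O'$ be open sets homeomorphic to $\RR^m$, with a structure on $O'$. The inclusion $\Aut_{\sf c}(O)\to\Aut_{\sf c}(O')$ of discrete groups of compactly supported automorphisms is a homology isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{gauge} for a structure on $U$ is a positive homogeneous function $\ell$ on $U\times\RR_{>0}$ which is PL in the charts. A locally finite sum of nonnegative homogeneous PL functions, supported in charts, gives a gauge. A gauge $\ell$ given near a compact set $C$ extends. Indeed, take its minimum with such a sum which is supported in the domain of $\ell$ and exceeds $\ell$ near $C$, and then add terms supported away from $C$.

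The level set $\{\ell=1\}$ is the graph of a continuous function $U\to\RR_{>0}$. It is a PL manifold, since in a chart it is a piece of a star-shaped polyhedral sphere. A PL homeomorphism between two such level sets extends homogeneously to an isomorphism of conical structures. Conversely, a PL structure on the graph of any continuous function $U\to\RR_{>0}$ determines a conical structure with a gauge.

Statements (1) and (2) now follow from the existence and uniqueness of PL structures in dimensions one and two, in their relative forms~\cite{Mo}.

For (3), choose a gauge on $O'$. Both $O$ and $O'$ are then exhausted by PL balls. Given compact sets $C\subset O$ and $C'\subset O'$, uniqueness of regular neighborhoods gives a compactly supported PL homeomorphism $h$ of $O'$ which is the identity near $C$ and has $h(C')\subset O$. A bar chain involves finitely many group elements, so it has compact support. Conjugation by a suitable $h$ carries a given cycle of $\Aut_{\sf c}(O')$ into $\Aut_{\sf c}(O)$, without changing its homology class. This proves surjectivity. If a cycle supported in $C$ bounds a chain supported in $C'$, then conjugation by $h$ fixes the cycle and moves the chain into $\Aut_{\sf c}(O)$. This proves injectivity.
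\end{proof}

By Lemmas~\ref{holonomy} and~\ref{unique}(2), a family of structures on $S$ is a flat $G_n$-bundle together with a trivialization as a $\GG_n$-bundle. For $T\in\cD$ we thus have $\cF(S)(T)=G_n\backslash C(T,\GG_n)$, with $G_n$ acting freely. Therefore
\begin{equation}\label{FS}
|\cF(S)|\simeq\ov{\sB G}_n~.
\end{equation}

\subsection{Open manifolds}
Let $\cF^\flat(U)(T)$ be the set of germs, along the diagonal $\{(t,x,x)\}$, of conical structures on $(T\times U)\times U$ over $T\times U$. Recall Haefliger's correspondence between groupoid structures and foliated microbundles~\cite{Hae}. Under it, and up to the contractible choice of a radial coordinate away from the diagonal, such a germ is a $\Gamma_n^*$-structure on $T\times U$ whose reduced normal microbundle is identified with the tangent microbundle of $U$. Thus $|\cF^\flat(U)|\simeq\Lift(U)$, naturally in $U$.

Pullback along $(t,x,y)\mapsto(t,y)$ defines a map $\cF(U)\to\cF^\flat(U)$. It regards the charts of a family as a $\Gamma_n^*$-structure on $T\times U$. For $U=S$ it is, through~\eqref{FS}, the map of Theorem~\ref{duality}.

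We use Gromov's theorem~\cite[\S2.2.2]{Gro}. It states that if $\Phi$ is a microflexible, diffeomorphism-invariant continuous sheaf on a smooth manifold $U$ without compact components, then $\Phi(U)\to\Phi^\flat(U)$ is a weak equivalence. Here $\Phi^\flat(U)$ consists of families of germs along the diagonal, as above. \emph{Microflexible} means the following. Let $C'\subset C$ be compact, and take a family of sections near $C$ parametrized by a compact polyhedron. Then every deformation of this family near $C'$ extends, for a short time, to a deformation near $C$.

\begin{prop}\label{open}
If $U$ is a smooth $m$-manifold without compact components, then $|\cF(U)|\to\Lift(U)$ is an equivalence.
\end{prop}

\begin{proof}
We follow Haefliger's reduction to a transversality problem~\cite{Hae}. A relative homotopy class is represented by a disc $T$ and an element $\xi\in\cF^\flat(U)(T)$ whose restriction to $\partial T$ comes from $\cF(U)(\partial T)$. Represent $\xi$ by a structure on an open set $W\subset(T\times U)\times U$. After shrinking $W$, this structure is pulled back along $(t,x,y)\mapsto(t,y)$ over $\partial T$.

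For $U'\subset U$ open, let $\Phi(U')$ consist of the continuous maps $f\colon U'\to W$ for which the composites $\phi f$ are locally charts. Families in $\Phi(U')$ are defined by the same condition with parameters. This is a diffeomorphism-invariant continuous sheaf, and pullback of structures gives a map $\Phi\to\cF$.

We check that $\Phi$ is microflexible, suppressing the compact parameter space from the notation. Let $f$ be given near $C$, with a deformation $f_s$ near $C'$. For small $s$, and $x$ in a fixed compact neighborhood of $C'$, there is a unique point $e_s(x)$ close to $x$ such that $f(e_s(x))$ lies on the local leaf through $f_s(x)$. As in Lemma~\ref{holonomy}, the $e_s$ are embeddings, and $e_0$ is the inclusion. By the Edwards--Kirby theorem, they agree on a smaller neighborhood $N$ of $C'$ with compactly supported homeomorphisms $\widehat e_s$, where $\widehat e_0=\mathrm{id}$.

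Choose a cutoff function $\chi$ which is supported in $N$ and equal to $1$ near $C'$. For $x\in N$, join the projections of $f\widehat e_s(x)$ and $f_s(x)$ to $T\times U$ by the short geodesic, and lift it to their common local leaf. Move $f\widehat e_s(x)$ along the fraction $\chi(x)$ of this lift. This does not change the values of the maps $[\phi]$, so the result lies in $\Phi$. It is the required extension of $f_s$.

The inclusion of $W$ is a $T$-family in $\Phi^\flat(U)$, with image $\xi$. Over $\partial T$, slide the coordinate $x$ to $y$ along short geodesics. This is a homotopy in $\Phi^\flat(U)$ with constant image in $\cF^\flat(U)$. It ends at the family $y\mapsto(t,y,y)$, which lies in $\Phi(U)$. So the class of $\xi$ comes from a relative homotopy class of $(\Phi^\flat(U),\Phi(U))$, and this is trivial by Gromov's theorem.
\end{proof}

\subsection{Excision}
Let $D\subset S$ be a closed hemisphere. Fix $T\in\cD$ and $\sigma\in\cF(\partial D)(T)$. Regard a subspace $V\subset T$ as the presheaf of continuous maps into $V$, and form the strict fiber product of presheaves
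\[
\cE_V=V\times_{\cF(\partial D)}\cF(D)~.
\]

\begin{lemma}\label{fibration}
For each $t\in T$, the map $|\cE_{\{t\}}|\to|\cE_T|$ is a homology isomorphism.
\end{lemma}

\begin{proof}
Fix $t_0\in T$. By Lemma~\ref{unique}(1), extend $\sigma_{t_0}$ to a structure $\alpha$ on an open neighborhood $U$ of $D$. Lemma~\ref{holonomy} and the Edwards--Kirby theorem give a neighborhood $V_0$ of $t_0$ and a family $(k_t)_{t\in V_0}$ of homogeneous homeomorphisms of $U$, such that $\widehat\sigma:=k^*\alpha$ restricts to $\sigma$ near $\partial D$. After shrinking $V_0$, there is an open disc $O$ contained in every $k_t(\mathring D)$. Let $V$ be an open subset or a point of $V_0$. We will show that a natural map
\begin{equation}\label{local}
V\times\sB\Aut_{\sf c}(O,\alpha)\longrightarrow|\cE_V|
\end{equation}
is a homology isomorphism.

Let $\bA(T')$ be the group of $T'$-families of homogeneous homeomorphisms of $\mathring D$ with a common compact support. Its realization is contractible, by the Alexander trick and the convexity of the space of radial factors. Consider the map
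\[
V\times\bA\longrightarrow\cE_V~,\qquad(\tau,h)\longmapsto(\tau,h^*\tau^*\widehat\sigma)~.
\]
It is surjective on points by Lemma~\ref{unique}(1). Lemma~\ref{holonomy} shows that it is locally surjective on families; the uniqueness in that lemma ensures that two families which agree near $\partial D$ have trivializations which agree near $\partial D$. So its image has the same homology as $\cE_V$.

For $g\in\Aut_{\sf c}(U,\alpha)$, define the open set
\[
V_g=\{t\in V\mid \operatorname{supp}(g)\subset k_t(\mathring D)\}~.
\]
An automorphism of a constant family over a connected base is constant. So for $\tau\colon T'\to V$, the stabilizer of $\tau^*\widehat\sigma$ in $\bA(T')$ consists of the elements $k^{-1}gk$ with $\tau(T')\subset V_g$. The image of $V\times\bA$ is the quotient by the free actions of these stabilizers. Replace this quotient by its bar construction, and discard the contractible factor $\bA$. We find that $|\cE_V|$ has the homology of the simplicial space
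\begin{equation}\label{bar}
[q]\longmapsto\coprod_{g_1,\dots,g_q}V_{g_1}\cap\dots\cap V_{g_q}~.
\end{equation}
The map~\eqref{local} is the inclusion of the terms in which all $g_i$ are supported in $O$.

Let $\cK_\bullet$ be the complex of sheaves on $V$ whose $q$th term is the sum, over $g_1,\dots,g_q$, of the extensions by zero of the constant sheaves $\ZZ$ on $V_{g_1}\cap\dots\cap V_{g_q}$. For any abelian group $A$, the cohomology of~\eqref{bar} with coefficients in $A$ is $\operatorname{Ext}^*_V(\cK_\bullet,A)$. This is seen by applying $\operatorname{Hom}(\cK_\bullet,-)$ to an injective resolution of the constant sheaf $A$. The stalk of $\cK_\bullet$ at $t$ is the bar complex of $\Aut_{\sf c}(k_t\mathring D,\alpha)$. By Lemma~\ref{unique}(3), the inclusion of the constant bar complex of $\Aut_{\sf c}(O,\alpha)$ is a quasi-isomorphism on stalks. So~\eqref{local} is an isomorphism on cohomology with all coefficients, and hence on homology.

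It follows that $|\cE_{\{t\}}|\to|\cE_V|$ is a homology isomorphism whenever $V\subset V_0$ is convex and open and $t\in V$. Cover $T$ by finitely many such sets $V$, for varying $t_0$. Their nonempty intersections are of the same kind, and the nerve of the cover is contractible because $T$ is. The second page of the Mayer--Vietoris spectral sequence for $\cE_T$ is the homology of this nerve with coefficients in a local system with fiber $H_*(|\cE_{\{t\}}|)$. It is concentrated in one column, and the lemma follows.
\end{proof}

We finish with the homology fibration theorem of McDuff and Segal~\cite{MS}. It states that if a diagram of spaces indexed by a category $I$ sends every morphism to a homology isomorphism, then each of its values maps by a homology isomorphism to the corresponding fiber of its homotopy colimit over $|I|$.

\begin{proof}[Proof of Theorem~\ref{duality}]
Write $S=D\cup D'$ as the union of two closed hemispheres. The square of presheaves
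\begin{equation}\label{square}
\vcenter{\xymatrix{
\cF(S)\ar[r]\ar[d]&\cF(D)\ar[d]\\
\cF(D')\ar[r]&\cF(\partial D)}}
\end{equation}
is a strict pullback. The space $|\cF(D)|$ is the homotopy colimit of the spaces $|\cE_T|$ over the category of pairs $(T,\sigma)$, and the classifying space of this category is $|\cF(\partial D)|$. By Lemma~\ref{fibration}, every map in this diagram is a homology isomorphism. So each strict fiber of the right vertical map of~\eqref{square} maps by a homology isomorphism to its homotopy fiber.

The same argument applies to the left vertical map, whose pullbacks to objects of $\cD$ are among the same presheaves $\cE_T$. The two maps have the same strict fibers. Therefore $|\cF(S)|$ maps by a homology isomorphism to the homotopy pullback of the other three realizations.

Apply Proposition~\ref{open} to tubular neighborhoods of $D$, $D'$, and $\partial D$, and pass to the filtered colimit. This identifies the homotopy pullback with
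\[
\Lift(D')\times_{\Lift(\partial D)}\Lift(D)\simeq\Lift(S)~,
\]
where each term denotes the sections of $\ov X$ over the indicated subset of $S$. With~\eqref{FS}, this proves the theorem.
\end{proof}

\end{document}
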